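\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\Gamma}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dev}{\mathrm{Dev}}
\newcommand{\Cdim}{\mathrm{Confdim}}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
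\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title[Strictly convex manifolds of large conformal dimension]{Strictly convex projective manifolds of finite volume and arbitrarily large conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geqslant 4$ we construct non-compact strictly convex projective manifolds $\Omega/\G$ of finite volume for which the conformal dimension of $\partial\Omega$ is arbitrarily large. The convex sets $\Omega$ therefore fall into infinitely many quasi-isometry classes, and the groups $\G$, which are Zariski-dense in $\SL_{n+1}(\R)$, are not isomorphic to lattices of $\mathrm{SO}_{n,1}(\R)$. The range $n\geqslant4$ is optimal. The construction also gives compact manifolds with the same properties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a properly convex open subset of the real projective space $\PP^n$, and let $\Aut(\Omega)$ be its stabilizer in $\SL_{n+1}(\R)$. This group preserves the Hilbert distance and the Busemann measure of $\Omega$. One calls $\Omega$ \emph{divisible} if some discrete subgroup $\G$ of $\Aut(\Omega)$ has a compact quotient, and \emph{quasi-divisible} if some such quotient has finite volume. The basic example is the ellipsoid, which is a model of the hyperbolic space $\HH^n$.

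Marquis \cite{Mar12} and Ballas and Marquis \cite{BM} showed that in every dimension there are strictly convex sets, other than the ellipsoid, with a non-compact quotient of finite volume. Their manifolds are deformations of hyperbolic manifolds: the group is isomorphic to a lattice of $\mathrm{SO}_{n,1}(\R)$ and the convex set is quasi-isometric to $\HH^n$. We show that the large-scale geometry can be very far from that of $\HH^n$.

\begin{thm}
Let $n\geqslant4$ and $\kappa>0$. There are a strictly convex open set $\Omega\subset\PP^n$ with $\mathcal C^1$ boundary and a discrete torsion-free group $\G\subset\SL_{n+1}(\Q)$ preserving $\Omega$ such that:
\begin{enumerate}
\item The manifold $\Omega/\G$ has finite volume and is not compact.
\item The group $\G$ has finite index in $\Aut(\Omega)$ and is Zariski-dense in $\SL_{n+1}(\R)$.
\item The space $(\Omega,d_\Omega)$ is Gromov-hyperbolic, and the conformal dimension of its boundary is finite and greater than $\kappa$.
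\end{enumerate}
The same statement holds with $\Omega/\G$ compact and $\G\subset\SL_{n+1}(\Q(\sqrt2))$.
\end{thm}

\begin{cor}
Let $n\geqslant 4$.
\begin{enumerate}
\item The strictly convex open subsets of $\PP^n$ having a non-compact quotient of finite volume fall into infinitely many quasi-isometry classes. So do the strictly convex divisible ones.
\item If $b\geqslant1$ and $\kappa\geqslant(n-1)b$, then $\G$ is not the fundamental group of a complete Riemannian $n$-manifold of finite volume with sectional curvature in $[-b^2,-1]$. In particular, it is not isomorphic to a lattice of $\mathrm{SO}_{n,1}(\R)$.
\end{enumerate}
\end{cor}

\begin{rema}
The hypothesis $n\geqslant4$ cannot be weakened. The ends of a strictly convex manifold of finite volume are projectively equivalent to hyperbolic cusps, and its group is hyperbolic relative to the cusp groups \cite[Theorems 0.4, 0.5 and 0.15]{CLT15}. For $n=2,3$, uniformization and geometrization then provide a hyperbolic metric of finite volume. It can be taken bi-Lipschitz to the Hilbert metric, so $\Omega$ is quasi-isometric to $\HH^n$.
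\end{rema}

\subsection{Hilbert geometry}

\subsubsection{Distance and measure}
An open subset of $\PP^n$ is \emph{properly convex} if it is convex and bounded in some affine chart, and \emph{strictly convex} if moreover its boundary contains no segment. The distance $d_\Omega(x,y)$ is half the logarithm of the cross-ratio of $x$, $y$ and the two points where their line meets $\partial\Omega$. The Busemann measure is the associated Hausdorff measure. The following facts are classical; see \cite{CLT15}.

\begin{fact}\label{f:basic}
The Busemann measure decreases when the convex set increases. A triangle is isometric to a normed plane. An automorphism $g$ of $\Omega$ moves every point by at least $\frac12\log(\lambda_{\max}/\lambda_{\min})$, where $\lambda_{\max}$ and $\lambda_{\min}$ are the extreme moduli of its eigenvalues.
\end{fact}

\subsubsection{Limits of convex sets}
Properly convex open sets are given the Hausdorff topology.

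\begin{fact}[Benz\'ecri \cite{Bz}]\label{f:benz}
The group $\mathrm{PGL}_{n+1}(\R)$ acts properly and cocompactly on the space of pairs $(\Omega,x)$ with $x\in\Omega$. If $n=2$ and $\Omega$ is not strictly convex, the closure of the orbit of $\Omega$ contains a triangle.
\end{fact}

\begin{fact}[Benoist {\cite[Proposition 1.6]{Ben03}}, Karlsson--Noskov \cite{KN}]\label{f:hyp}
If every properly convex open set in the closure of the orbit of $\Omega$ is strictly convex, then $\Omega$ is Gromov-hyperbolic. In that case $\partial\Omega$ is $\mathcal C^1$ and is the Gromov boundary of $\Omega$.
\end{fact}

\subsubsection{Conformal dimension}
Let $Y$ be a proper geodesic Gromov-hyperbolic space. Pansu's \emph{conformal dimension} $\Cdim\,\partial Y$ is the infimum of the Hausdorff dimensions of the metrics on $\partial Y$ quasisymmetric to a visual metric. If $Y$ embeds quasi-isometrically in $Y'$, then $\Cdim\,\partial Y\leqslant\Cdim\,\partial Y'$; see \cite{MT}. By Fact \ref{f:benz}, a Hilbert ball of radius $2$ is covered by a bounded number of balls of radius $1$. Hence $\Cdim\,\partial\Omega$ is finite whenever $\Omega$ is Gromov-hyperbolic \cite[Theorem 9.2]{BS}.

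\begin{fact}[Bourdon \cite{Bou}; see also \cite{MT}]\label{f:bourdon}
For $m,k\geqslant3$ there is a unique simply connected polygonal complex $I_{2m,k}$ whose faces are $2m$-gons and whose vertex links are complete bipartite graphs $K_{k,k}$. It is Gromov-hyperbolic and
\[
\Cdim\,\partial I_{2m,k}=1+\frac{\log(k-1)}{\operatorname{arccosh}(m-1)}.
\]
\end{fact}

\subsection{A short history of the examples}

\subsubsection{Deformations of hyperbolic manifolds}
Bending a compact hyperbolic manifold along a hypersurface, after Johnson and Millson \cite{JM}, gives non-homogeneous strictly convex divisible sets in every dimension \cite{Ben04}. Marquis \cite{Mar12} carried this over to finite volume. His analysis of the cusps was corrected in \cite{BM}, where it is shown that both strictly and non-strictly convex sets arise. Bobb \cite{Bob} obtained other types of cusps by multiple bending. Reflection groups give further examples in low dimension; see \cite{Mar17,FH}.

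\subsubsection{Other quasi-isometry types}
Strictly convex divisible sets not quasi-isometric to $\HH^n$ were found by Benoist \cite{Ben06} for $n=4$, and by Kapovich \cite{Kap} for all $n\geqslant4$ using the cone-manifolds of Gromov and Thurston \cite{GT}. To our knowledge, no non-compact analogue was available in arbitrary dimension. Nor, even in the compact case, were strictly convex examples known to fill infinitely many quasi-isometry classes in a fixed dimension.

The difficulty with cusps is the following. For $n\geqslant6$, a totally geodesic submanifold of codimension $2$ in a non-compact arithmetic hyperbolic manifold runs into the cusps. Changing the cone angle around it destroys the flatness of the cusp sections, unless the change is compensated in every cusp.

Separating quasi-isometry classes by a subspace of large conformal dimension is a known method. See \cite{CDSS} for Coxeter groups, and \cite{Ma,Pre} for recent infinite families of closed manifolds with pairwise non-quasi-isometric hyperbolic groups; \cite{Pre} also uses Bourdon's buildings. We are not aware of convex projective structures on those manifolds.

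\subsubsection{Ideas used here}
Bending along hypersurfaces that meet in codimension $2$ appears in \cite{Kap,BV,Mon}. Gluing pieces defined by different quadratic forms goes back to \cite{GPS}, and gluing arithmetic pieces in the pattern of a cell complex to \cite{CD}. Controlling intersections of hypersurfaces by congruences goes back to Millson \cite{Mil}. Our proof of convexity adapts the argument for complete Hessian metrics of \cite{SY,CLT18}.

\subsection{Plan}
In Section \ref{s:pieces} we build hyperbolic polyhedra whose corners are modelled on a periodic triangulation of the plane. The periodicity provides the compensation in the cusps. In Section \ref{s:bend} we glue these polyhedra, bending along their facets. Section \ref{s:conv} shows that the result is properly convex, Section \ref{s:vol} that the volume is finite, and Section \ref{s:gro} that the convex set is Gromov-hyperbolic. In Section \ref{s:dim} we embed a Bourdon building in it. Section \ref{s:zar} proves Zariski-density and concludes.

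\section{Construction of the hyperbolic pieces}\label{s:pieces}

Fix $n\geqslant4$ and $k\geqslant3$. We treat two cases together:
\[
\begin{array}{lllll}
\text{cusped case:}&\KK=\Q,&\OO=\Z,&\delta=3,&m=3;\\
\text{compact case:}&\KK=\Q(\sqrt2),&\OO=\Z[\sqrt2],&\delta=1+\sqrt2,&m=4.
\end{array}
\]
Put $d=1/\delta$. In both cases $\frac13\leqslant d<\frac12$ and $d/(1-d)=\cos(\pi/m)$.

A quadratic form is identified with its symmetric matrix. If $q$ is non-degenerate, $\langle\cdot,\cdot\rangle_q$ is the dual form on covectors, and $|\ell|_q^2=\langle\ell,\ell\rangle_q$. For $q'=q+c\ell^2$ one has
\begin{equation}\label{e:SM}
\det q'=(1+c|\ell|_q^2)\det q,\qquad
\langle\alpha,\beta\rangle_{q'}=\langle\alpha,\beta\rangle_q-\frac{c\,\langle\alpha,\ell\rangle_q\langle\beta,\ell\rangle_q}{1+c|\ell|_q^2}.
\end{equation}

\subsection{A triangulation of the plane}
On $\R^2$ with coordinates $(x,y)$, set for $0\leqslant j<k$
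\[
y_j=y-2jx,\qquad u_j=41^j(2x+5y_j),\qquad \nu_j=\frac{(1,2j)}{2\cdot41^j},
\]
so that
\begin{equation}\label{e:unu}
u_j(\nu_l)=41^{j-l}\big(1+5(l-j)\big).
\end{equation}
For a lattice segment $e$, let $\pm w_e$ be the primitive integral covectors vanishing on its direction.

\begin{prop}\label{p:plane}
There are a triangulation of $\R^2$ with vertex set $\Z^2$ and a positive definite integral form $q_\sigma$ for each triangle $\sigma$, all invariant under a finite index subgroup $\Lambda\subset\Z^2$, with the following properties.
\begin{enumerate}
\item If $\sigma$ and $\sigma'$ share an edge $e$, then $q_{\sigma'}-q_\sigma\in\Z w_e^2$.
\item For each vertex $v$ there are a form $q_v$, and finitely many numbers $c_a$ and covectors $w_a$, with the following property. For each triangle $\sigma\ni v$, no $w_a$ changes sign on $\sigma-v$, and $q_\sigma=q_v+\sum c_aw_a^2$, the sum being over those $a$ with $w_a\geqslant0$ on $\sigma-v$.
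\item The segment $[0,(1,2j)]$ is an edge. Call its $\Lambda$-translates \emph{special of index $j$}. Each triangle has at most one special edge, and some triangle containing $0$ has none.
\item If $\sigma$ has a special edge of index $j$, then $q_\sigma(\nu_j,\cdot)=u_j$, and its two other edges $e$ satisfy $w_e(\nu_j)^2\geqslant\frac34|w_e|^2_{q_\sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q^-=(2x+5y)^2+3y^2$, $q^+=q^-+144y^2$ and $q_j^\pm=41^{2j}q^\pm(x,y_j)$. We have
\[
41^2q^-(x,y)-q^+(x,y+2x)=284(x+y)^2+952(x+2y)^2+4756(x+3y)^2,
\]
both sides being $5992x^2+32912xy+46896y^2$. Let $w_1,\dots,w_r$ be the list of primitive covectors
\[
y_0;\quad x+y_1,\ x+2y_1,\ x+3y_1,\ y_1;\quad\dots;\quad x+y_{k-1},\ x+2y_{k-1},\ x+3y_{k-1},\ y_{k-1}.
\]
The slopes $0,1,\frac32,\frac53,2,3,\dots$ of their kernels increase, and in the half-plane $x>0$ each $w_a$ is positive above its kernel. Since $y_{j-1}=y_j+2x$, the identity gives positive integers $c_a$ such that the partial sum $q_0^-+c_1w_1^2+c_2w_2^2+\cdots$ equals $q_j^-$ just before the term in $y_j^2$, and $q_j^+$ just after it.

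In the coordinates $(x,y_j)$, let $\sigma_j^-$ be the triangle with vertices $(0,0),(1,0),(3,-1)$, and let $\sigma_j^+$ be the one with vertices $(0,0),(1,0),(1,1)$. Both have area $\frac12$. Choose an integer $M$, divisible by all the determinants $\det(w_a,w_b)$ with $a\neq b$, such that $|w_a|<M$ on all the $\sigma_j^\pm$. The lines $\{w_a\in M\Z\}$ cut the plane into convex lattice polygons. To the polygon with interior point $\xi$ assign the form
\[
q_0^-+\sum_ac_a\,\chi(w_a(\xi))\,w_a^2,
\]
where $\chi$ is the indicator function of $(0,M)+2M\Z$. These data are invariant under $\Lambda=2M\Z^2$. The triangle $\sigma_j^\pm$ lies in a single polygon, whose form is $q_j^\pm$. Triangulate the polygons $\Lambda$-invariantly, using all lattice points and all translates of the $\sigma_j^\pm$. Give each triangle the form of its polygon. Properties (1) and (2) follow from the formula, after changing the signs of some $w_a$ in (2).

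The triangles with a special edge are the translates of the $\sigma_j^\pm$. The only vertex of $\sigma_j^\pm$ in $\Lambda$ is $0$, and the slope of its second edge at $0$ is not an even integer. The $\sigma_j^\pm$ lie in $\{x\geqslant0\}$. This proves (3).

Finally $q_j^\pm=u_j^2+41^{2j}h_\pm y_j^2$ with $h_-=3$ and $h_+=147$, so $q_j^\pm(\nu_j,\cdot)=u_j$. The angle $\theta$ between $\nu_j$ and a vector $(x,y_j)$ satisfies $\tan^2\theta=h_\pm y_j^2/(2x+5y_j)^2$. The other edges have directions $(3,-1),(2,-1)$ for $\sigma_j^-$, and $(1,1),(0,1)$ for $\sigma_j^+$. In each case $\tan^2\theta\geqslant3$, that is, $\sin^2\theta\geqslant\frac34$. This is (4).
\end{proof}

Every triangle has area $\frac12$. So its three covectors $w_e$, suitably signed, sum to zero, and each takes the values $\pm1$ on the two other edge vectors.

\subsection{States and labels}
Write the points of $V=\R^{n+1}=\R^2\times\R^2\times\R^{n-4}\times\R$ as $(\xi_1,\xi_2,z,t)$. A \emph{state} is a pair $s=(\sigma_1,\sigma_2)$ of triangles, each taken modulo $\Lambda$. There are finitely many states. Put
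\[
q_s=q_{\sigma_1}(\xi_1)+q_{\sigma_2}(\xi_2)+|z|^2-\delta t^2,
\]
and write $\langle\cdot,\cdot\rangle_s$ for its dual form. We attach to $s$ two finite sets of covectors with coefficients in $\OO$, called its \emph{labels}.

The set $\E_s$ of \emph{edge labels} consists of the twelve covectors $\pm w_e(\xi_i)$, where $e$ is an edge of $\sigma_i$. For such a label $w$, let $s^w$ be the state obtained by replacing $\sigma_i$ with its neighbour across $e$. Then $w\in\E_{s^w}$, $(s^w)^w=s$, and $q_{s^w}=q_s+cw^2$ for an integer $c$.

Let $\mu_{i,j}=t-u_j(\xi_i)$. If $\sigma_i$ has a special edge of index $j$, put $\mu_i=\mu_{i,j}$; then $|\mu_i|_s^2=1-d$. The set $\M_s$ of \emph{mirror labels} is empty if neither triangle has a special edge, and is $\{\pm\mu_i\}$ if only $\sigma_i$ has one. If both have one, then $\langle\mu_1,\mu_2\rangle_s=-d=-(1-d)\cos(\pi/m)$, and we take the dihedral root system
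\[
\M_s=\{\pm\mu_1,\ \pm\mu_2,\ \pm(\mu_1+\lambda\mu_2),\ \pm(\lambda\mu_1+\mu_2)\},\qquad\lambda=2\cos(\pi/m)\in\{1,\sqrt2\}.
\]
In all cases $\M_s$ is stable under its own reflections, its elements have square norm $1-d$, and $2\langle\mu,\mu'\rangle_s/|\mu|_s^2\in\OO$ for $\mu,\mu'\in\M_s$.

\begin{lemm}\label{l:labels}
Let $\mu\in\M_s$ and $w\in\E_s$. If $\langle\mu,w\rangle_s^2\leqslant|\mu|_s^2|w|_s^2$, then $\langle\mu,w\rangle_s=0$ and $\mu\in\M_{s^w}$.
\end{lemm}

\begin{proof}
Say $w=w_e(\xi_1)$. The conclusion is clear if $\mu=\pm\mu_2$. Otherwise $\sigma_1$ has a special edge, of some index $j$, and $\langle\mu,w\rangle_s=a\,w_e(\nu_j)$ with $|a|\geqslant1$. Since $1-d<\frac34$, Proposition \ref{p:plane}(4) forces $e$ to be the special edge. Then $w_e(\nu_j)=0$ and $\M_{s^w}=\M_s$.
\end{proof}

\subsection{Roots and cells}
Let $N$ be an integer so large that the labels of any one state are distinct modulo $N$. It will be increased in Lemmas \ref{l:gram} and \ref{l:base}. Let $\G(N)$ be the principal congruence subgroup of level $N$ of $\SL_{n+1}(\OO)$.

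\begin{defi}
A \emph{marked form} is a pair $(s,q)$, where $s$ is a state and $q$ is a form of signature $(n,1)$ with entries in $\OO$ such that
\[
q\equiv q_s\pmod N,\qquad\det q=\det q_s.
\]
In the compact case we also require the Galois conjugate of $q$ to be positive definite.

A \emph{root} of $(s,q)$ is a covector $\ell$ with coefficients in $\OO$ such that $\ell\equiv\bar\ell\pmod N$ and $|\ell|_q^2=|\bar\ell|_s^2$ for some label $\bar\ell$ of $s$. It is an \emph{edge root} or a \emph{mirror root} according to its label. For a mirror root $\alpha$, we write $R_\alpha$ for the $q$-orthogonal reflection in $\ker\alpha$.
\end{defi}

The next lemma says that roots which meet, even at infinity, meet as their labels do.

\begin{lemm}\label{l:gram}
If $N$ is large enough, the following holds for every marked form $(s,q)$. If two roots $\ell,\ell'$ vanish on a vector $x\neq0$ with $q(x)\leqslant0$, then $\langle\ell,\ell'\rangle_q=\langle\bar\ell,\bar\ell'\rangle_s$.
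\end{lemm}

\begin{proof}
The adjugate matrices of $q$ and $q_s$ are congruent modulo $N$, so
\[
\det(q_s)\big(\langle\ell,\ell'\rangle_q-\langle\bar\ell,\bar\ell'\rangle_s\big)\in N\OO.
\]
The dual form of $q$ is positive semi-definite on the annihilator of $x$. By Cauchy--Schwarz, the displayed number is bounded independently of $N$ and $q$. In the compact case so is its conjugate, because the conjugate of $q$ is definite. Hence it vanishes for large $N$.
\end{proof}

Let $K$ be a compact subset of $\{q<0\}$. The roots vanishing somewhere on $K$ have bounded coefficients, with bounded conjugates, since their norms are prescribed. So the root hyperplanes are locally finite in $\{q<0\}$. For $q=q_s$ the bound does not depend on $N$, and therefore:
\begin{equation}\label{e:model}
\text{for $N$ large, each root of $(s,q_s)$ vanishing somewhere on $K$ equals its label.}
\end{equation}

\begin{defi}
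A \emph{cell} is a triple $(s,q,D)$, where $(s,q)$ is a marked form and $D$ is the closure in $\{q<0\}$ of a component of the complement of the root hyperplanes in $\{q<0\}$.
\end{defi}

Thus $D$ is the cone over a convex polyhedron in the hyperbolic space of $q$. The group $\G(N)$ acts on marked forms, roots and cells, and preserves states and labels.

\subsection{Horoballs}
Fix $\eta\in(0,\frac12)$, independent of $N$, such that $\eta|w|_s<1$ for all labels $w$ of all states $s$. For a marked form $(s,q)$ and $q(x)<0$, define $\rho(x)=\eta$ in the compact case. In the cusped case define
\[
\rho(x)=\min\Big(\eta,\ \min_p\frac{-q(x,p)}{\sqrt{-q(x)}}\Big),
\]
where $p$ runs over the primitive integral isotropic vectors with $q(x,p)<0$. The function $\log\rho$ is $1$-Lipschitz for the hyperbolic metric.

\begin{lemm}\label{l:horo}
\begin{enumerate}
\item If $\rho(x)<\eta$, exactly one vector $p$ gives a value less than $\eta$, and every root vanishing at $x$ vanishes at $p$.
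\item For each $\varepsilon>0$ there are finitely many cells, and a compact subset of each, such that every pair formed by a cell and a point of it with $q(x)=-1$ and $\rho(x)\geqslant\varepsilon$ can be moved into one of these subsets by $\G(N)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose $q(x)=-1$. Write $p=a(x+v)$, where $a=-q(x,p)<\eta$ and $v$ is a unit vector orthogonal to $x$. For another such vector $p'$ we get $|q(p,p')|\leqslant2\eta^2<1$. So $q(p,p')=0$ and $p=p'$. If a root $\ell$ vanishes at $x$, then $|\ell(p)|\leqslant a|\ell|_q<1$, so $\ell(p)=0$.

For (2) we use reduction theory \cite{BHC,Bor}. Forms over $\OO$ of given non-zero determinant fall into finitely many $\G(N)$-orbits. The stabilizer in $\G(N)$ of a marked form is a lattice of $\mathrm O(q)$. It is uniform in the compact case. In the cusped case its cusps are the rational isotropic lines. So it acts cocompactly on $\{q=-1,\ \rho\geqslant\varepsilon\}$, and a compact set meets only finitely many cells.
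\end{proof}

\section{Bending}\label{s:bend}

\subsection{Crossing a facet}
Let $\ell$ be an edge root of $(s,q)$ with label $w$, and write $q_{s^w}=q_s+cw^2$. \emph{Crossing} $\ell$ means replacing $(s,q)$ by
\[
(s',q')=(s^w,\ q+c\ell^2).
\]
The forms $q$ and $q'$ agree on $\ker\ell$ and give this hyperplane the same pole. So this is the usual projective bending, written in terms of quadratic forms.

\begin{lemm}\label{l:cross}
The pair $(s',q')$ is a marked form, $\ell$ is one of its roots, and crossing $\ell$ again gives back $(s,q)$.

Let $x\in\ker\ell$ be non-zero with $q(x)\leqslant0$, and let $\alpha$ be a root of $(s,q)$ vanishing at $x$.
\begin{enumerate}
\item If $\alpha$ is an edge root, then for some $j\in\Z$ the covector $\alpha+j\ell$ is an edge root of $(s',q')$, with label $\bar\alpha+jw$.
\item If $\alpha$ is a mirror root, then $\langle\alpha,\ell\rangle_q=0$, and $\alpha$ is a mirror root of $(s',q')$ with the same label and the same reflection.
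\end{enumerate}
\end{lemm}

\begin{proof}
Clearly $q'\equiv q_{s'}$. By \eqref{e:SM},
\[
\det q'/\det q=1+c|\ell|_q^2=1+c|w|_s^2=\det q_{s'}/\det q_s,
\]
and this is a positive rational number. So $q'$ has the required determinant. It also has the same signature as $q$ in each real embedding. The second formula of \eqref{e:SM} gives $|\ell|^2_{q'}=|w|^2_{s'}$. This proves the first assertions.

In case (1), there is $j\in\Z$ with $\bar\alpha+jw\in\E_{s'}$. Indeed, let $w=w_e(\xi_i)$. If $\bar\alpha=\pm w$, or if $\bar\alpha$ comes from the other triangle, take $j=0$. Otherwise $\bar\alpha$ takes the value $\pm1$ on the vector of $e$. A label of the neighbouring triangle takes the same value, and the difference of the two lies in $\Z w$.

In case (2), Lemmas \ref{l:gram} and \ref{l:labels} give $\langle\alpha,\ell\rangle_q=0$ and $\bar\alpha\in\M_{s'}$; take $j=0$. The vector dual to $\alpha$ lies in $\ker\ell$, so it is the same for $q$ and $q'$.

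In both cases, Lemma \ref{l:gram} shows that $(\alpha,\ell)$ has the same Gram matrix for $q$ as $(\bar\alpha,w)$ has for $q_s$. By \eqref{e:SM} the same is true for $q'$ and $q_{s'}$. Hence $|\alpha+j\ell|^2_{q'}=|\bar\alpha+jw|^2_{s'}$.
\end{proof}

By the lemma, applied in both directions, the roots of $(s,q)$ and of $(s',q')$ cut the same hyperplanes on $\ker\ell\cap\{q<0\}$. So if a cell $C=(s,q,D)$ has a facet in $\ker\ell$, there is a unique cell $C'=(s',q',D')$ with the same facet on the other side of $\ker\ell$.

\subsection{Gluing the tiles}
Let $G$ be the group of matrices over $\KK$ of size $n+1$ and determinant $\pm1$. A \emph{tile} is a class $[g,C]$, where $g\in G$ and $C=(s,q,D)$ is a cell, for the relation $[g\gamma,C]=[g,\gamma C]$, $\gamma\in\G(N)$. It has the state $s$, the support $gD$, the form $q\circ g^{-1}$ and the roots $\ell\circ g^{-1}$.

A tile has one neighbour across each facet. It is $[g,C']$ if the facet is given by an edge root, and $[gR_\alpha,C]$ if it is given by a mirror root $\alpha$. This relation is well defined and symmetric.

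Let $X$ be the disjoint union of the supports of all the tiles, with neighbours glued along their common facet. The inclusions of the supports define a map $\dev:X\to V$, and the forms of the tiles define a negative function $Q$ on $X$. The groups $G$ and $\R_{>0}$ act on $X$, and $\dev$ is equivariant. We write $\ell_+=\max(\ell,0)$.

\begin{prop}\label{p:local}
The space $X$ is Hausdorff, its tiling is locally finite, and $\dev$ is a local homeomorphism. Near each point, in the chart $\dev$, the function $Q$ is the sum of a quadratic form and of finitely many terms $c\,\ell_+^2$ with $c\in\R$ and $\ell\in V^*$. In particular $Q$ is $\mathcal C^1$.
\end{prop}

\begin{proof}
It suffices to consider a point $x$ of a tile $[1,(s,q,D)]$, with $s=(\sigma_1,\sigma_2)$. In this proof we only consider roots vanishing at $x$. They lie in a positive definite subspace. By Lemma \ref{l:gram}, they therefore satisfy every linear relation satisfied by their labels.

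If $\alpha$ and $\beta$ are mirror roots, then $2\langle\alpha,\beta\rangle_q/|\alpha|_q^2$ lies in $\OO$ and equals the corresponding number for the labels. So $\beta\circ R_\alpha$ is again a mirror root. The mirror roots thus form the root system of a finite reflection group $W_x$. This group preserves $q$, and it fixes the edge roots by Lemma \ref{l:cross}(2).

Let $E_i$ be the span of those labels of edge roots that come from $\sigma_i$. Sending labels to roots defines a linear isometric embedding $\varphi:E=E_1\oplus E_2\to V^*$. If $\dim E_i=2$, then all six labels of $\sigma_i$ occur, since the third pair is obtained from any two by a sum or a difference. So the edge roots are exactly the $\varphi(w)$ with $w\in\E_s\cap E$. Let $\pi:V\to E_1^*\times E_2^*$ be the transpose of $\varphi$. Near $x$ we have
\[
D=\pi^{-1}(S_1\times S_2)\cap S,
\]
where $S$ is a Weyl chamber of $W_x$ and $S_i$ is one of the cones cut out in $E_i^*$ by the labels.

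Complete $S_i$ to a fan $\F_i$ covering $E_i^*$, whose cones $S_\tau$ are indexed by triangles $\tau$.
\begin{itemize}
\item If $\dim E_i=0$, there is one cone, indexed by $\sigma_i$.
\item If $E_i=\R w_e$, there are two half-lines, indexed by $\sigma_i$ and its neighbour across $e$.
\item If $\dim E_i=2$, then $S_i=\epsilon\,\R_+(\sigma_i-v)$ for a vertex $v$ of $\sigma_i$ and a sign $\epsilon$. Take the cones $S_\tau=\epsilon\,\R_+(\tau-v)$ for all triangles $\tau\ni v$.
\end{itemize}
For $\tau=(\tau_1,\tau_2)$, let $s_\tau$ be the corresponding state. The difference $q_{s_\tau}-q_s$ is a combination of squares of elements of $E$, so it may be viewed as a form on $E_1^*\times E_2^*$. Put
\[
q^\tau=q+(q_{s_\tau}-q_s)\circ\pi.
\]
Apply Lemma \ref{l:cross} along any sequence of adjacent cones of $\F_1\times\F_2$. By induction, $(s_\tau,q^\tau)$ is a marked form, its edge roots are the $\varphi(w)$ with $w\in\E_{s_\tau}\cap E$, and its mirror roots and their reflections are those of $(s,q)$. Let $C_\tau$ be its cell that coincides with $\pi^{-1}(S_{\tau_1}\times S_{\tau_2})\cap S$ near $x$. This cell depends only on $\tau$, and adjacent cones give neighbouring cells.

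The tiles containing $x$ are therefore exactly the $[h,C_\tau]$ with $h\in W_x$. Near $x$, their supports and their gluings are those of the product of $\F_1$, $\F_2$ and the fan of Weyl chambers. So $\dev$ is a homeomorphism near $x$. Two distinct points with the same image lie in no common tile, hence have disjoint neighbourhoods. Finally, the form of $[h,C_\tau]$ is $q^\tau$, and the expression for $Q$ follows from Proposition \ref{p:plane}(1) and (2).
\end{proof}

The functions $\rho\circ g^{-1}$ on the tiles also glue, to a $G$-invariant function $\rho$ on $X$. Indeed, if $\rho(x)<\eta$ at a point of a facet, the root of that facet vanishes at $p$ by Lemma \ref{l:horo}. Then neither $p$ nor $q(p,\cdot)$ changes when the facet is crossed.

\subsection{The group}
Let $o=(0,0,0,1)$. Let $\sigma=(\sigma_1,\sigma_2)$ be a pair of triangles containing $0$, with state $s$. All the edge labels of $s$ are roots of $(s,q_s)$ vanishing at $o$. By \eqref{e:model}, for $N$ large no other root vanishes at $o$. Let $C_\sigma$ be the cell of $(s,q_s)$ given near $o$ by $\xi_i\in\R_+\sigma_i$. By the last proof, the $[1,C_\sigma]$ are the tiles around one point of $X$, still written $o$.

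Let $Z$ be the component of $X$ containing $o$, and let $\Gh$ be its stabilizer in $G$. An element of $G$ which sends one point of $Z$ into $Z$ belongs to $\Gh$. So Lemma \ref{l:horo}(2) gives:
\begin{equation}\label{e:cocpt}
\text{for every $\varepsilon>0$, the group $\Gh$ acts cocompactly on $Z\cap\{Q=-1,\ \rho\geqslant\varepsilon\}$.}
\end{equation}
Define vectors and reflections by
\[
b_{1,j}=\frac{-2\,(\nu_j,0,0,d)}{1-d},\qquad b_{2,j}=\frac{-2\,(0,\nu_j,0,d)}{1-d},\qquad r_{i,j}(x)=x-\mu_{i,j}(x)\,b_{i,j}.
\]

\begin{lemm}\label{l:base}
If $N$ is large enough, then all the $r_{i,j}$ belong to $\Gh$, and in the cusped case $\inf_Z\rho=0$.
\end{lemm}

\begin{proof}
Let $\sigma_0\ni0$ be a triangle with no special edge. Take $\sigma=(\sigma_j^+,\sigma_0)$. The segment from $o$ to $(\nu_j,0,0,1)$ lies in $\{q_s<0\}$ and ends on $\ker\mu_{1,j}$. By \eqref{e:model}, near this segment the cell $C_\sigma$ is given by $\xi_1\in\R_+\sigma_j^+$, $\xi_2\in\R_+\sigma_0$ and $\mu_{1,j}\geqslant0$. So it has a facet in $\ker\mu_{1,j}$. The reflection of this mirror root is $r_{1,j}$. Hence $r_{1,j}$ sends the tile $[1,C_\sigma]$ to a neighbour, and it preserves $Z$. The same argument applies to $r_{2,j}$.

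In the cusped case take $\sigma=(\sigma_0,\sigma_0)$. The form $q_s$ has rank at least $5$, so it is isotropic over $\Q$ by Meyer's theorem, and its rational points are dense in its quadric. Choose, independently of $N$, a primitive integral isotropic vector $p$ with $t>0$ and with $\xi_1,\xi_2$ interior to $\R_+\sigma_0$. The function $\rho$ tends to $0$ along the ray $o+\R_+p$. Outside a compact part of the ray, independent of $N$, a root vanishing at a point of the ray vanishes at $p$, hence at $o$. By \eqref{e:model}, only labels vanish on the ray. The ray therefore lies in $C_\sigma$.
\end{proof}

From now on $N$ is fixed.

\section{Proof of convexity}\label{s:conv}

\begin{theo}\label{t:conv}
The map $\dev$ is a homeomorphism from $Z$ onto an open convex cone containing no line. The group $\Gh$ is discrete.
\end{theo}

\begin{proof}
Let $\psi=-\frac12\log(-Q)$. On a tile with form $q$, the Hessian of $\psi$ at $x$ is
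\[
v\mapsto-\frac{q(v)}{q(x)}+2\,\frac{q(x,v)^2}{q(x)^2}.
\]
This is the sum of the hyperbolic metric and of $d\psi^2$. These positive definite metrics agree on vectors tangent to a common facet. They define a $\Gh$-invariant length metric on $Z$. The functions $\psi$ and $\log\rho$ are $1$-Lipschitz. By \eqref{e:cocpt}, every bounded set therefore lies in the $\Gh$-orbit of a compact set. So $Z$ is complete, and its closed balls are compact by the Hopf--Rinow theorem.

Call a path $\gamma:[0,1]\to Z$ a \emph{segment} if $\dev\circ\gamma$ is affine. The function $\psi\circ\gamma$ is then $\mathcal C^1$ and piecewise smooth, and
\begin{equation}\label{e:length}
\mathrm{length}(\gamma)^2=\Big(\int_0^1\sqrt{(\psi\circ\gamma)''}\Big)^2\leqslant(\psi\circ\gamma)'(1)-(\psi\circ\gamma)'(0).
\end{equation}
Fix $x\in Z$. The set of endpoints of segments starting at $x$ is non-empty, and it is open because $\dev$ is a local homeomorphism. Let us show that it is closed. Let $\gamma_j$ be segments from $x$ to points $y_j\to y$. The right side of \eqref{e:length} equals $(d\psi_{y_j}-d\psi_x)(\dev\,y_j-\dev\,x)$, which is bounded. So the $\gamma_j$ stay in a compact set, where they are equicontinuous. A subsequence converges to a segment from $x$ to $y$.

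Any two points of $Z$ are thus joined by a segment. Hence $\dev$ is injective and its image is convex. The function $\sqrt{-Q}$ is $\mathcal C^1$ and concave on each tile, so it is concave. It is positive, so it would be constant on any complete line. This is impossible since the Hessian of $\psi$ is definite.

An element of $\Gh$ close to the identity fixes a given tile $[1,C_\sigma]$. It therefore lies in $\G(N)\cap\mathrm O(q_s)$, which is discrete.
\end{proof}

We identify $Z$ with its image, and we let $\Omega\subset\PP^n$ be its projection. It is a properly convex open set, on which $\Gh$ acts faithfully and properly. The function $\rho$ descends to $\Omega$.

\section{Finiteness of the volume}\label{s:vol}

In the compact case, $\Omega/\Gh$ is compact by \eqref{e:cocpt}. In the cusped case it is not compact, by Lemma \ref{l:base}. Call \emph{cusp} a component $\B$ of $\{\rho<\eta\}$ in $\Omega$. Let $\Gh_\B$ be its stabilizer and put $\Sigma=\B\cap\{\rho=\eta/2\}$. By \eqref{e:cocpt}, there are finitely many orbits of cusps, and $\Sigma/\Gh_\B$ is compact.

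\subsection{The shape of a cusp}

\begin{prop}\label{p:cusp}
For each cusp $\B$ there is an affine chart, with coordinates $(\zeta,h)\in\R^{n-1}\times\R$, in which
\[
\Omega=\{h>F(\zeta)\},\qquad\B=\{h>f(\zeta)+\tfrac12\eta^{-2}\},\qquad h-f(\zeta)=\tfrac12\rho^{-2}\ \text{ on }\B.
\]
The functions $F$ and $f$ differ by bounded amounts from a quadratic polynomial $f_0$ with positive definite Hessian. The group $\Gh_\B$ acts affinely, preserves $h-f(\zeta)$, and acts cocompactly on the variable $\zeta$.
\end{prop}

\begin{proof}
The isotropic vector $p$ and the covector $p^\flat=-q(p,\cdot)$, where $q$ is the form of a tile, are the same throughout $\B$. They are therefore fixed by $\Gh_\B$. Work in the chart $\{p^\flat=1\}$, with $p$ as the vertical direction $\partial/\partial h$. The variable $\zeta$ runs over the affine space $A=\{p^\flat=1\}/\R p$, with direction $U=\ker p^\flat/\R p$. On a tile we have $Q(x+hp)=Q(x)-2h$. By Lemma \ref{l:horo}(1), a tile meets $\B$ in a union of vertical half-lines $\{Q<-\eta^{-2}\}$. So $\Sigma$ is connected, and the projection $\Sigma\to A$ is a local homeomorphism.

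The form of each tile meeting $\B$ induces a Euclidean form on $U$. We claim that only finitely many forms arise. Take such a tile, and let $E$ be the span of the labels of its edge roots vanishing at $p$. These roots induce covectors on $U$, with the same inner products. By Lemma \ref{l:gram}, sending labels to these covectors defines a linear map $\varphi:E\to U^*$.

Now cross a facet meeting $\B$. If it is given by an edge root, then $E$ and $\varphi$ do not change, by Lemma \ref{l:cross}(1) with $x=p$. The form on $U$ changes by the image of $q_{s'}-q_s$ under $\varphi$. If the facet is given by a mirror root, then by Lemma \ref{l:cross}(2) the state, the form and the edge roots vanishing at $p$ are all unchanged. So the form on $U$ depends only on the state of the tile, which proves the claim.

These forms define a $\Gh_\B$-invariant length metric on $\Sigma$, which is complete by cocompactness. By the claim, $\Sigma\to A$ distorts lengths by a bounded factor. It is therefore a covering, hence a homeomorphism. So $Q=2(f(\zeta)-h)$ on $\B$, for a $\mathcal C^1$ piecewise quadratic function $f$ on $A$ whose Hessians are the forms above.

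The group $\Gh_\B$ acts on $A$ affinely, properly and cocompactly. It permutes the finitely many forms, so it preserves their sum. By Bieberbach's theorem it contains a lattice of translations, and the Hessian of $f$ is periodic under this lattice. Thus $f$ is the sum of a periodic function and of a quadratic polynomial $f_0$, whose Hessian is the average of that of $f$.

The point $[p]$ lies in $\partial\Omega$. Every vertical hyperplane meets $\B$, so $\ker p^\flat$ is the supporting hyperplane at $[p]$. Hence $\Omega$ lies in the chart and is the region above the graph of a finite convex function $F$. The function $F-f$ is continuous and $\Gh_\B$-invariant, so it is bounded.
\end{proof}

\subsection{Two consequences}

\begin{coro}\label{c:vol}
The quotient $\Omega/\Gh$ has finite volume, and $\Gh$ is finitely generated.
\end{coro}

\begin{proof}
For $c$ large, $\Omega$ contains the ellipsoid $\{h>f_0+c\}$. Outside a compact set, the quotient is covered by finitely many sets $K\times[h_0,\infty)$, one for each orbit of cusps, with $K$ compact and $h_0$ large. Such a set has finite hyperbolic volume in that ellipsoid. By Fact \ref{f:basic} it has finite volume in $\Omega$.

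The set $\{\rho\geqslant\eta/2\}$ is connected, because each $\Sigma$ is. The group $\Gh$ acts on it properly and cocompactly, so $\Gh$ is finitely generated.
\end{proof}

\begin{coro}\label{c:limits}
Let $x_j\in\Omega$. If $\rho(x_j)\to0$, then $(\Omega,x_j)$ converges to a pointed ellipsoid modulo $\mathrm{PGL}_{n+1}(\R)$. Every properly convex open set in the closure of the orbit of $\Omega$ is an ellipsoid or is projectively equivalent to $\Omega$.
\end{coro}

\begin{proof}
We may assume that the $x_j$ lie in one cusp. Then $(h-f_0)(x_j)\to\infty$. Send $x_j$ to a fixed point by an affine automorphism of the paraboloid $\{h>f_0\}$. This map multiplies $h-f_0$ by a factor tending to $0$. So the image of $\Omega$ lies between the sets $\{h>f_0\pm\varepsilon_j\}$, with $\varepsilon_j\to0$. This proves the first assertion.

If $\rho(x_j)$ does not tend to $0$, then $\Gh$ moves a subsequence of $(x_j)$ into a compact set. The second assertion now follows from the properness in Fact \ref{f:benz}.
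\end{proof}

\section{Gromov-hyperbolicity}\label{s:gro}

The hyperbolic metrics of the tiles may have cone angles smaller than $2\pi$, so we cannot argue by curvature. As in \cite{Ben04}, the point is to exclude triangles. We do this with the special form of $Q$.

\subsection{Walls}

\begin{lemm}\label{l:walls}
There is a $\Gh$-invariant family of hyperplanes $H=\ker\ell_H$, locally finite in $Z$ and called \emph{walls}, such that on $Z$
\[
Q=q_0+\sum_Hc_H(\ell_H)_+^2,
\]
where $q_0$ is a quadratic form and the sum is locally finite.
\end{lemm}

\begin{proof}
Let $H=\ker\ell_H$ be any hyperplane meeting $Z$. By Proposition \ref{p:local}, near each point of $H\cap Z$ the jump of the Hessian of $Q$ across $H$ is almost everywhere equal to one constant multiple $2c_H\ell_H^2$ of $\ell_H^2$. Since $H\cap Z$ is connected, $c_H$ does not depend on the point. The walls are the hyperplanes with $c_H\neq0$.

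Choose the $\ell_H$ negative at a fixed generic point of $Z$. The sum is then locally finite. Its difference with $Q$ is locally a quadratic form, hence is a quadratic form.
\end{proof}

\subsection{Strict convexity}

\begin{prop}\label{p:notri}
No section of $\Omega$ by a projective plane is a triangle.
\end{prop}

\begin{proof}
First, $\rho$ is bounded away from $0$ on every triangular section. Otherwise, by Corollary \ref{c:limits}, a section of an ellipsoid would be a limit of triangles.

Let $\Delta$ be a triangular section, with vertices represented by $p_1,p_2,p_3\in\partial Z$. Call a wall $H$ \emph{generic} for $\Delta$ if it meets $\Delta$ and contains no vertex. Its \emph{centre} is then the point $\big[\sum_ip_i/|\ell_H(p_i)|\big]$ of $\Delta$. Doubling a suitable coordinate of the centre gives a point of $H$. So $H$ passes within $\frac12\log2$ of its centre.

By \eqref{e:cocpt}, a ball of radius $1$ centred in $\Delta$ meets a bounded number of walls. A wall meeting a disc of radius $r\geqslant1$ in the normed plane $\Delta$ meets its boundary circle, which is covered by $O(r)$ such balls. So the disc contains $O(r)$ centres, while its area is proportional to $r^2$. It follows that there are points $x_j\in\Delta$ at distance at least $j$ from every centre.

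Choose $\gamma_j\in\Gh$ such that, along a subsequence, $\gamma_jx_j$ converges in $\Omega$ and $\gamma_j\Delta$ converges to a triangular section $\Delta'$. A wall generic for $\Delta'$ would be generic for $\gamma_j\Delta$ for large $j$, with its centre at bounded distance from $\gamma_jx_j$. This is impossible. So every wall meeting $\Delta'$ contains a vertex of $\Delta'$.

Let $p'_1,p'_2,p'_3\in\partial Z$ represent these vertices, and put $P(a_1,a_2,a_3)=Q(\sum a_ip'_i)$ for $a_i>0$. By Lemma \ref{l:walls}, on the cube $[\varepsilon,1]^3$ the function $P$ is a finite sum of terms, each of which is quadratic or independent of one variable. The alternating sum of such a term over the vertices of the cube is zero. Therefore
\begin{equation}\label{e:cube}
\sum_{a\in\{\varepsilon,1\}^3}(-1)^{\#\{i\,:\,a_i=\varepsilon\}}P(a)=0.
\end{equation}

Let $\theta(x)=\int_{Z^*}e^{-\alpha(x)}d\alpha$ be the characteristic function of the cone $Z$, where $Z^*$ is the dual cone. It is $\Gh$-invariant, homogeneous of degree $-(n+1)$, and tends to infinity at $\partial Z$. So $|Q|^{(n+1)/2}\theta$ is a continuous $\Gh$-invariant function on $\Omega$, and it is bounded on $\Delta'$ by \eqref{e:cocpt}. Hence seven terms of \eqref{e:cube} tend to $0$ with $\varepsilon$. We obtain $P(1,1,1)=0$, which contradicts $Q<0$.
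\end{proof}

\begin{coro}\label{c:hyp}
The set $\Omega$ is strictly convex and Gromov-hyperbolic, and $\partial\Omega$ is $\mathcal C^1$.
\end{coro}

\begin{proof}
Suppose that some plane section $S$ of $\Omega$ is not strictly convex. By Fact \ref{f:benz}, there are points $x_j\in S$ such that $(S,x_j)$ converges to a pointed triangle modulo projective maps. A limit of $(\Omega,x_j)$ then has a triangular section. This contradicts Corollary \ref{c:limits} and Proposition \ref{p:notri}. So $\Omega$ is strictly convex. By Corollary \ref{c:limits}, Fact \ref{f:hyp} applies.
\end{proof}

\section{Conformal dimension}\label{s:dim}

\subsection{A reflection subgroup}
Let $W\subset\Gh$ be generated by the $2k$ reflections $r_a$, $a=(i,j)$, of Lemma \ref{l:base}. We call $i$ the \emph{family} of $a$. The Cartan matrix $A_{a,a'}=\mu_a(b_{a'})$ is given by
\[
A_{(1,j),(2,l)}=A_{(2,l),(1,j)}=-2\cos\frac\pi m,\qquad A_{(i,j),(i,l)}=-2\,\frac{d-u_j(\nu_l)}{1-d}.
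\]
For $j<l$, formula \eqref{e:unu} gives
\begin{equation}\label{e:cartan}
\tfrac16<d-\tfrac6{41}\leqslant d-u_j(\nu_l)<\tfrac12,\qquad d-u_l(\nu_j)>164.
\end{equation}
So all the off-diagonal entries are negative, and $A_{a,a'}A_{a',a}>4$ when $a\neq a'$ are in the same family.

The cone $\mathcal K=\bigcap_a\{\mu_a\geqslant0\}$ contains $o$ in its interior, and each $\mu_a$ defines a facet of it. Under these conditions, Vinberg's theorem \cite{Vin} states that the cones $w\mathcal K$, $w\in W$, have disjoint interiors, and that
\[
W=\big\langle\,r_a\ \big|\ r_a^2=1,\ (r_{1,j}r_{2,l})^m=1\,\big\rangle.
\]
The Davis complex of this Coxeter group is simply connected, with $2m$-gonal faces and vertex links $K_{k,k}$. It is therefore $I_{2m,k}$, and $W$ is quasi-isometric to it.

\subsection{The building is undistorted}

\begin{prop}\label{p:qi}
The orbit map $w\mapsto wo$ is a quasi-isometric embedding of $W$ in $(\Omega,d_\Omega)$. Consequently
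\[
\Cdim\,\partial\Omega\geqslant1+\frac{\log(k-1)}{\operatorname{arccosh}(m-1)}.
\]
\end{prop}

\begin{proof}
Let $H_a$ be the fixed set of $r_a$ in $\Omega$, and let $\Omega_0$ be the projection of $\mathcal K\cap Z$. Suppose $a\neq a'$ are in the same family. Then $r_{a'}r_a$ has eigenvalues $\lambda,\lambda^{-1},1,\dots,1$, with $\lambda+\lambda^{-1}=A_{a,a'}A_{a',a}-2>2$. For $x\in H_a$ and $y\in H_{a'}$ we have $d_\Omega(x,r_{a'}r_ax)\leqslant2d_\Omega(x,y)$. By Fact \ref{f:basic}, there is $\varepsilon>0$ such that $d_\Omega(H_a,H_{a'})>2\varepsilon$ for all such pairs.

Let $x\in\Omega_0$, and let $J$ be the set of $a$ with $d_\Omega(x,H_a)\leqslant\varepsilon$. It contains at most one index of each family. So it generates a finite reflection group $W_J$, whose elements have word length at most $m$.

Let $y$ satisfy $d_\Omega(x,y)\leqslant\varepsilon$. If $\mu_a(y)<0$, then $[x,y]$ meets $H_a$. Hence $a\in J$, and $d_\Omega(x,r_ay)\leqslant d_\Omega(x,y)$ by the triangle inequality at the crossing point. Replace $y$ by $r_ay$ and repeat. This process takes place in the finite reflection group $W_J$, so it stops. Thus $y\in W_J\Omega_0$.

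Now cut the segment $[o,wo]$ into at most $d_\Omega(o,wo)/\varepsilon+1$ pieces of length at most $\varepsilon$. By induction, $wo\in w'\Omega_0$ for some $w'$ of word length at most $m(d_\Omega(o,wo)/\varepsilon+1)$. Since $o$ is interior to $\mathcal K$, we have $w'=w$. The orbit map is also Lipschitz, so it is a quasi-isometric embedding. Fact \ref{f:bourdon} gives the inequality.
\end{proof}

\section{Minimality and Zariski-density}\label{s:zar}

By Corollary \ref{c:vol} and Selberg's lemma, $\Gh$ has a torsion-free subgroup $\G$ of finite index contained in $\SL_{n+1}(\KK)$.

\subsection{The limit set}

\begin{lemm}\label{l:min}
The action of $\G$ on $\partial\Omega$ is minimal.
\end{lemm}

\begin{proof}
Consider a ray of $\Omega$. If it meets $\{\rho\geqslant\eta/2\}$ at arbitrarily large times, its endpoint is a limit point of $\G$ by \eqref{e:cocpt}. Otherwise it eventually stays in $\B\cap\{\rho\leqslant\eta/2\}$ for a single cusp $\B$. By Proposition \ref{p:cusp}, its endpoint is then $[p]$, which is the limit of an orbit of $\Gh_\B$. So the limit set is all of $\partial\Omega$. A non-elementary group acting properly on a proper Gromov-hyperbolic space acts minimally on its limit set.
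\end{proof}

\subsection{Zariski-density}
We follow the argument of \cite[\S5]{Mar12}, which rests on the following result.

\begin{theo}[Benoist \cite{Ben00}, as stated in {\cite[\S5.3]{Mar12}}]
A discrete subgroup of $\SL_{n+1}(\R)$ which preserves a properly convex open set, and acts minimally on its boundary, is Zariski-dense either in $\SL_{n+1}(\R)$ or in a conjugate of $\mathrm{SO}_{n,1}(\R)$.
\end{theo}

\begin{coro}\label{c:zar}
The group $\G$ is Zariski-dense in $\SL_{n+1}(\R)$ and has finite index in $\Aut(\Omega)$.
\end{coro}

\begin{proof}
If $\G$ is not Zariski-dense, it preserves an ellipsoid. A power of $r_{1,0}r_{1,1}$ lies in $\G$, and its attracting fixed point lies both on $\partial\Omega$ and on the boundary of the ellipsoid. By Lemma \ref{l:min}, $\Omega$ is that ellipsoid.

The $r_a$ are then orthogonal reflections for some form $B$, and $A_{a,a'}=2B(b_a,b_{a'})/B(b_a,b_a)$. The entries between different families are symmetric and non-zero, so all the $B(b_a,b_a)$ are equal. Hence $A$ is symmetric, which contradicts \eqref{e:cartan}.

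The Lie algebra of $\Aut(\Omega)$ is normalized by $\G$. It is thus a proper ideal of $\mathfrak{sl}_{n+1}(\R)$, so it is zero, and $\Aut(\Omega)$ is discrete. Since $\Omega/\G$ has finite volume, the index is finite.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Theorem]
Choose $k$ so that the bound of Proposition \ref{p:qi} exceeds $\kappa$. The quotient $\Omega/\G$ is compact exactly in the compact case, as noted at the start of Section \ref{s:vol}. The other assertions are Corollaries \ref{c:vol}, \ref{c:hyp} and \ref{c:zar}.
\end{proof}

\begin{proof}[Proof of the Corollary]
The conformal dimension of $\partial\Omega$ is a finite quasi-isometry invariant of $\Omega$, and it is unbounded in both cases. This gives (1).

For (2), suppose that $\G$ is the fundamental group of such a manifold, with universal cover $Y$. Then $\G$ is hyperbolic relative to the cusp groups of $Y/\G$, if there are any. These groups are virtually nilpotent and not virtually cyclic.

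By Proposition \ref{p:qi}, the group $W'=W\cap\G$ is undistorted in $\G$, and its non-trivial elements act loxodromically on $\Omega$. A virtually nilpotent subgroup of $\G$ containing such an element is virtually cyclic. So $W'$ meets every cusp group trivially. A finitely generated undistorted subgroup of a relatively hyperbolic group is relatively quasiconvex \cite[Theorem 1.5]{Hru}. Hence $W'$ acts convex cocompactly on $Y$, and $I_{2m,k}$ embeds quasi-isometrically in $Y$.

The space $Y$ is $\mathrm{CAT}(-1)$, and its balls of radius $r$ have volume $O(e^{(n-1)br})$. So its standard visual metric has Hausdorff dimension at most $(n-1)b$. We get $\kappa<\Cdim\,\partial I_{2m,k}\leqslant(n-1)b$, a contradiction.
\end{proof}

\end{document}
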